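\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{frontmatter}

\title{On the contraction of convex hypersurfaces by powers of the mean curvature in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed strictly convex hypersurface in $\mathbb R^{n+1}$ that moves with speed $H^\alpha$, $\alpha>1$, shrinks to a point in finite time. The question is whether it becomes round. For $n\ge3$ this has been known only under pinching or symmetry assumptions. We prove it without such assumptions for every $\alpha>1$, in all dimensions $n\ge n_0(\alpha)$. The proof has two parts. First, a maximum principle argument gives bounds on the diameter, the speed and the enclosing balls of the rescaled solution, with constants independent of the dimension. Second, we average the evolution equations against a solution of the adjoint linearized equation. The entropy of that solution gains a factor $n$, which is enough to absorb the gradient terms that obstruct pinching estimates.
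\end{abstract}

\end{frontmatter}

\section{Introduction}

\subsection{Motion by a power of the mean curvature}

Let $M_t=\partial\Omega_t\subset\mathbb R^{n+1}$ be smooth closed hypersurfaces with position vector $X$, outward unit normal $\nu$ and shape operator $A$. We call them \emph{strictly convex} if all principal curvatures $\lambda_i$ are positive. Write $H=\sum\lambda_i$ and $h=H/n$. For a fixed $\alpha>1$ we consider the evolution equation
\begin{equation}\label{flow}
\partial_tX=-F\nu,\qquad F=h^\alpha .
\end{equation}
It differs from the flow with speed $H^\alpha$ by a constant change of the time scale. Throughout,
\[
\beta=\alpha+1,\qquad \gamma=1-1/\alpha .
\]
A sphere that vanishes at time $T$ has radius $R(t)=(\beta(T-t))^{1/\beta}$.

We use three known facts about \eqref{flow} with strictly convex $M_0$.

\begin{itemize}
\item[(F1)] (Schulze \cite{Sch05}.) The solution is smooth and strictly convex on a finite maximal interval $[0,T)$, and it contracts to a point as $t\to T$. We take this point as the origin.
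\item[(F2)] (Andrews \cite{And94}; see also \cite[Theorem 13]{AMZ13}.) Let $F(\theta,t)$ be the speed at the point with normal $\theta$. Then $t^{\alpha/\beta}F(\theta,t)$ is nondecreasing in $t$.
\item[(F3)] (Schulze \cite{Sch06}.) There is a constant $c(n,\alpha)<n^{-n}$ with the following property. If $\det A>c(n,\alpha)H^n$ everywhere on $M_t$ for some $t$, then $M_t/R(t)$ converges to the unit sphere in $C^\infty$ as $t\to T$, exponentially in $-\log R(t)$.
\end{itemize}
When the conclusion of (F3) holds, one says that $M_t$ contracts to a \emph{round point}.

\subsection{Geometric background: the round point problem}

For $\alpha=1$ and $n\ge2$, Huisken \cite{Hui84} proved that every strictly convex hypersurface contracts to a round point. For $\alpha>1$ the same assertion has remained open since the work of Schulze. Schn\"urer and Schulze proved it for $n=2$ and $\alpha\le5$ in the appendix of \cite{Sch06}. Andrews and McCoy \cite{AM12} extended (F3) to general speeds, again for pinched initial data. Li, Wang and Wu \cite{LWW21} treated axially symmetric hypersurfaces for a restricted range of exponents. These results rest on maximum principles for functions of the principal curvatures. The gradient terms in such arguments become unfavorable as $\alpha$ grows; see Franzen \cite{Fra15} for the case of surfaces.

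Closed strictly convex self-similar solutions of \eqref{flow} are spheres, by Gao, Li and Ma \cite{GLM18}. For powers of the Gauss curvature, the corresponding classification \cite{BCD17} yields convergence because a monotone entropy is available \cite{AGN16}. Recently Luo, Wei, Zhang and Zhou \cite{LWZZ26} found an entropy for the flows by the elementary symmetric functions $\sigma_k$, $2\le k\le n-1$, and proved convergence to a round point without pinching. Their theorem is the closest in spirit to ours, but it does not include powers of $H$. To our knowledge, the literature contains no pair $n\ge3$, $\alpha>1$ for which all strictly convex solutions of \eqref{flow} are shown to become round.

\subsection{Overview of results and methods}

Our main result, Theorem \ref{thm2}, states that for every $\alpha>1$ and all $n\ge n_0(\alpha)$, every strictly convex solution of \eqref{flow} contracts to a round point. Thus for each exponent the problem is settled in all but finitely many dimensions. The dimensions $n<n_0(\alpha)$ are not treated here.

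In Section \ref{sec:bounds} we bound the rescaled solution by constants that depend only on $\alpha$. We first show that it eventually encloses a ball of radius $n^{\delta-1}$, with $\delta=\delta(\alpha)>0$. This is much larger than $1/n$, the scale at which a single principal curvature can account for $H$. We then apply the maximum principle to a combination of three quantities: the exterior ball curvature of Andrews, Langford and McCoy \cite{ALM13}, Tso's quotient \cite{Tso85}, and $|X|^2$. The idea of balancing a radius of curvature times the speed against $|X|^2$ appears, for self-similar solutions, in \cite{BCD17,GLM18}.

In Section \ref{sec:round} we prove roundness. We integrate against a solution of an adjoint equation, as in the work of Perelman \cite{Per02} and Evans \cite{Eva10}, and use its entropy in the manner of Nash \cite{Nas58}. The area element decays at the rate $FH=nFh$. The factor $n$ allows us to bound the averaged deviation from a sphere by $C/n$ times an average of the squared traceless curvature. A second estimate bounds the latter average by $Cn^{1-\delta}$ times the deviation. For large $n$ it follows that both are integrable in time. As in \cite{LWZZ26}, closeness to a ball is obtained before two-sided curvature bounds.

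\section{Dimension-free bounds for solutions of the evolution equation (\ref{flow})}
\label{sec:bounds}

The letters $C,c$ denote positive constants that depend \emph{only on $\alpha$}. ``For large $n$'' means for $n$ above a threshold depending only on $\alpha$.

Let $s=X\cdot\nu$ be the support function, and let
\[
k(X)=\inf_{Y\in M_t\setminus\{X\}}\frac{2(X-Y)\cdot\nu}{|X-Y|^2}
\]
be the curvature of the smallest ball that contains $\Omega_t$ and touches $M_t$ at $X$. Thus
\begin{equation}\label{ball}
0<k\le\min_i\lambda_i\le h,\qquad k|X-Y|^2\le2(X-Y)\cdot\nu\quad\text{for all }Y\in\Omega_t .
\end{equation}
The \emph{rescaled solution} is $M_t/R(t)$, with time variable $\tau=-\log R(t)$. It satisfies the following estimates.

\begin{theorem}\label{thm1}
Let $\alpha>1$, $\delta=(\alpha-1)/(4\alpha^2)$ and $\rho=n^{\delta-1}$, and let $n$ be large. For every closed strictly convex solution of \eqref{flow} there is $\tau_0$ such that for $\tau\ge\tau_0$ the rescaled solution satisfies
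\begin{equation}\label{bounds}
|X|\le C,\qquad F\le C,\qquad k\ge cF,
\end{equation}
and encloses a ball of radius $\rho$ whose center $x_0$ satisfies $|x_0|\le2\rho$.
\end{theorem}

\begin{remark}
Only $\tau_0$ depends on the initial hypersurface. The center $x_0$ may depend on time. Note that $\delta\le1/16$ and $\alpha\delta<1/4$.
\end{remark}

\noindent\emph{Proof of Theorem \ref{thm1}.} There are four steps. Step 1 collects the evolution equations, and Step 2 produces the inscribed ball. Step 3 bounds $F/k$ by a power of $1+|X|^2$ smaller than one. Step 4 introduces the adjoint equation and deduces the diameter bound.

\medskip
\noindent{\bf Step 1.} \emph{Evolution equations.}

At a fixed normal $\theta$ we have $\partial_ts=-F$. Hence (F2) gives, for $T/2\le t\le t'<T$,
\begin{equation}\label{harnack}
F(\theta,t)\le2F(\theta,t'),\qquad s(\theta,t)-s(\theta,t')\ge\tfrac12(t'-t)F(\theta,t).
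\end{equation}
From now on we consider only $t\ge T/2$, that is, $\tau\ge\tau_*:=-\log R(T/2)$. All quantities refer to the rescaled solution unless stated otherwise. Letting $t'\to T$ in \eqref{harnack} gives
\begin{equation}\label{Fs}
F\le2\beta s .
\end{equation}
We use the notation
\begin{gather*}
D=\frac{\alpha F}{H}=\frac{\alpha}{n}F^\gamma,\qquad a=\nabla\log F,\qquad z=Fh,\qquad B=D\Bigl(|A|^2-\frac{H^2}{n}\Bigr),\\
q=|X|^2,\qquad p=\frac{\nu}{F},\qquad f=\frac sF,\qquad y=\frac kF .
\end{gather*}
Here $B\ge0$ and $D|A|^2=\alpha z+B$. With time derivatives taken along the trajectories of \eqref{flow}, set
\[
\cL=\partial_\tau-D(\Delta+2a\cdot\nabla).
\]

\begin{lemma}\label{lem:evol}
The area element satisfies $\partial_\tau\,d\mu=n(1-z)\,d\mu$, and for $j\in\mathbb R$
\begin{align}
\cL\log F&=\alpha(z-1)+B-D|a|^2,\label{logF}\\
\cL F^j&=jF^j\bigl(D|A|^2-(j+1)D|a|^2-\alpha\bigr),\label{Fj}\\
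\cL p&=\alpha p,\qquad \cL f=\beta(f-1),\label{pf}\\
\cL q&=2q+2(\alpha-1)Fs-2\alpha F^\gamma-4Da\cdot X.\label{q}
\end{align}
The function $y$ is locally semiconcave in space and time. In the viscosity sense, and hence almost everywhere,
\begin{equation}\label{y}
\cL y\ge(\alpha-1)y(1-Fk).
\end{equation}
\end{lemma}

\begin{proof}
We compute before rescaling. Put $\cP=\partial_t-D\Delta-D|A|^2$. The standard evolution equations (see \cite{Sch05}) read $\partial_t\nu=\nabla F$, $\partial_t\,d\mu=-FH\,d\mu$, and
\begin{gather*}
\cP F=0,\qquad\cP\nu=0,\qquad\cP s=-\beta F,\qquad(\partial_t-D\Delta)X=(\alpha-1)F\nu,\\
\cP A=F''\,\nabla H\otimes\nabla H-(\alpha-1)FA^2,
\end{gather*}
where $F''=d^2F/dH^2>0$. For any function $Z$,
\[
(\partial_t-D\Delta-2Da\cdot\nabla)(Z/F)=\cP Z/F .
\]
Rescaling adds the term $jZ$ to the equation of a quantity $Z$ of dimension (length)$^j$. This gives \eqref{logF}--\eqref{q} and the equation for $d\mu$. It also reduces \eqref{y} to
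\begin{equation}\label{k}
\cP k\ge-(\alpha-1)Fk^2 .
\end{equation}

We prove \eqref{k} by the two-point computation of \cite{ALM13}. Let a smooth function $\varphi$ satisfy $\varphi\le k$ near $(X,t)$ for times up to $t$, with equality at $(X,t)$. If the infimum defining $k$ is not attained, then $k=\min\lambda_i$ at this point, and the inequality for $\cP\varphi$ follows from the equation for $A$.

Suppose the infimum is attained at $Y$. Put $U=X-Y$ and $d=|U|$. The function $Z=U\cdot\nu-\varphi d^2/2$ of the two points attains its minimum $0$ there. Let $e_i$ be principal directions at $X$ and $U_i=U\cdot e_i$. The first order conditions are
\[
\nu_Y=\nu-kU,\qquad\nabla_i\varphi=2(\lambda_i-k)U_i/d^2 .
\]
The reflected vectors $e_i^*=e_i-2U_iU/d^2$ form an orthonormal tangent frame at $Y$. Differentiate $Z$ twice along geodesics with velocities $(e_i,e_i^*)$ and sum over $i$. Since $\nu\cdot\nu_Y=1-k^2d^2/2$ and $\Delta\nu=\nabla H-|A|^2\nu$, we obtain
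\[
0\le H_Y-H+U\cdot\nabla H+\frac{d^2}{2}\bigl(Hk^2-|A|^2k-\Delta\varphi\bigr)-\frac4{d^2}\sum_i(\lambda_i-k)U_i^2 .
\]
The time derivative gives
\[
0\ge F_Y-F+D\,U\cdot\nabla H+\frac{d^2}{2}\bigl(Fk^2-\partial_t\varphi\bigr).
\]
Now $\lambda_i\ge k$, and $F_Y-F\ge D(H_Y-H)$ because $F$ is convex in $H$. Combining the two inequalities proves \eqref{k}.

Finally, in a chart in which $X$ and $Y$ have coordinates $x$ and $x+l\xi$ with $|\xi|=1$, Taylor's formula shows that the quotient defining $k$ extends smoothly to $l=0$. So $k$ is locally the minimum of a compact family of smooth functions. The same holds for $y$, which is therefore semiconcave.
\end{proof}

\noindent{\bf Step 2.} \emph{An inscribed ball.}

\begin{lemma}\label{lem:ball}
For large $n$ and all sufficiently large $\tau$, the rescaled solution encloses a ball of radius $\rho$ with center $|x_0|\le2\rho$.
\end{lemma}

\begin{proof}
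Define
\[
w(\tau)=\min\{s(\theta)+s(\theta'):\ |\theta|=|\theta'|=1,\ \theta\cdot\theta'\le1/2\}.
\]
We claim that
\begin{equation}\label{halve}
\tau\ge\tau_*+3,\quad w(\tau)\le6\rho\qquad\Longrightarrow\qquad w(\tau-3)\le w(\tau)/2 .
\end{equation}
Since $w$ has a positive minimum on $[\tau_*,\tau_*+3]$, iterating \eqref{halve} shows that $w(\tau)>6\rho$ for all large $\tau$. Let $\theta_*$ minimize $s$ at such a time. Then $s(\theta)\ge3\rho$ whenever $\theta\cdot\theta_*\le1/2$. For $x_0=-2\rho\theta_*$ we get $s(\theta)-x_0\cdot\theta\ge\rho$ for all $\theta$, as required.

To prove \eqref{halve}, extend $s$ to a convex function on $\mathbb R^{n+1}$, homogeneous of degree one. Its Hessian at $\xi\neq0$ vanishes on $\xi$ and equals $|\xi|^{-1}A^{-1}$ on $\xi^\perp$. Let $\theta,\theta'$ realize $w=w(\tau)$, and put
\[
\Pi=(\theta-\theta')^\perp,\qquad\zeta=\theta+\theta'\in\Pi .
\]
The vectors $\theta,\theta'$ lie on opposite sides of $\Pi$, at distance at least $1/2$ from it, and both project to $\zeta/2$. Let $\ell=s(\theta_0)$ be the minimum of $s$ over unit vectors of $\Pi$. Then $\ell|\zeta|\le s(\zeta)\le w$.

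We first bound $\ell$ from below. At a point $\xi$ of the segment from $\theta$ to $\theta_0$ we have $1/4\le|\xi|\le1$ and $s(\xi)\le w+\ell$. The component of $\theta_0-\theta$ orthogonal to $\xi$ has length $|\theta\wedge\theta_0|/|\xi|\ge1/2$. By \eqref{Fs}, the principal curvatures at the normal $\xi/|\xi|$ are at most $H\le Cn(w+\ell)^{1/\alpha}$. This bounds the second derivative of $s$ along the segment from below, and so
\[
s(\theta+\theta_0)\le s(\theta)+\ell-cn^{-1}(w+\ell)^{-1/\alpha}.
\]
The same holds for $\theta'$. On the other hand,
\[
s(\theta+\theta_0)+s(\theta'+\theta_0)\ge s(\zeta+2\theta_0)\ge\ell(2-|\zeta|)\ge2\ell-w .
\]
Hence $w+\ell\ge c(nw)^{-\alpha}\ge cn^{-\alpha\delta}$. Since $w\le6n^{-15/16}$ and $\alpha\delta<1/4$, for large $n$ we get
\begin{equation}\label{ell}
\ell\ge cn^{-\alpha\delta},\qquad w\le\ell/13 .
\end{equation}

Next we find a slow point with normal near $\theta$. For $v\in\Pi$,
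\[
s(\theta+v)\ge s(\zeta+v)-s(\theta')\ge\ell|v|-2w .
\]
Let $v_0=5w/\ell$. The function $s(\theta+v)-w|v|^2/v_0^2$ is at most $w$ at $v=0$ and at least $2w$ for $|v|=v_0$. So it has an interior minimum on $\{v\in\Pi:|v|\le v_0\}$. At the corresponding point $\xi=\theta+v$ we have $|\xi|\ge1/2$ and $s(\xi)\le2w$, and the Hessian of $s$ on $\Pi$ is at least $2\ell^2/(25w)$. Every vector of $\xi^\perp$ is the orthogonal projection of a vector of $\Pi$, so the same lower bound holds on $\xi^\perp$. Thus at the normal $\tilde\theta=\xi/|\xi|$ we have $s\le4w$ and, by \eqref{ell},
\[
F\le(25w/\ell^2)^\alpha\le Cw\,n^{-(\alpha-1)(1/2-\delta)} .
\]
The same construction at $\theta'$ gives $\xi'$ and $\tilde\theta'$. Since $\xi\cdot\xi'\le-1/4+(6w/\ell)^2<0$, the pair $\tilde\theta,\tilde\theta'$ is admissible in the definition of $w$. By \eqref{harnack}, the unrescaled speeds at these normals were at most twice as large at earlier times. Therefore
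\[
w(\tau-3)\le e^{-3}\bigl(8w+Cw\,n^{-(\alpha-1)(1/2-\delta)}\bigr)\le w/2
\]
for large $n$.
\end{proof}

\noindent{\bf Step 3.} \emph{A maximum principle for the enclosing balls.}

\begin{lemma}\label{lem:max}
Let $\vartheta=1-1/(32\beta)$. For large $n$ and all sufficiently large $\tau$,
\[
1/y\le C(1+q)^\vartheta .
\]
\end{lemma}

\begin{proof}
Let $V=b+q-4D/\gamma$, where $b=b(\alpha)\ge2$ will be fixed shortly. By \eqref{Fs}, $(b+q)/2\le V\le b+q$ for large $n$. Equations \eqref{Fj} and \eqref{q}, with $4Da\cdot X\le q+4D^2|a|^2$, give
\[
\cL V\ge q+2(\alpha-1)Fs-2\alpha F^\gamma-4\alpha^2F^2|A|^2/H^2 .
\]
We have $2\alpha F^\gamma\le q+C$ by \eqref{Fs}. Where $F\le1$ the last term is bounded, and elsewhere $H\ge n$. Hence
\begin{equation}\label{V}
\cL V\ge2(\alpha-1)Fs-C_1-\frac{4\alpha^2F^2|A|^2}{nH},
\end{equation}
with $C_1=C_1(\alpha)$ independent of $b$. Fix $b=2+8C_1/(\alpha-1)$.

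We remove the last term of \eqref{V} with Tso's quotient \cite{Tso85}. Consider an interval $[\tau',\tau'+1]$ with $\tau'$ large. Take the ball given by Lemma \ref{lem:ball} at time $\tau'+2$, and keep it fixed in the unrescaled variables. On our interval it has rescaled center $x_1$ and radius $r$, with $|x_1|\le1$ and $r\ge e^{-2}\rho$. Set
\[
\Theta=\frac{F}{s-x_1\cdot\nu-r}.
\]
By \eqref{harnack}, $0<\Theta\le4\beta$. The denominator is at most $|X|+1$, so $\Theta^2\ge F^2/(4V)$. Since $\partial_\tau x_1=x_1$ and $\partial_\tau r=r$, equations \eqref{Fj} and \eqref{pf} give
\[
\cL\Theta^{-1}=\beta\Theta^{-1}-\beta+\alpha r|A|^2/H,\qquad\text{hence}\qquad
\cL\Theta\le C-\alpha r\Theta^2|A|^2/H .
\]
Let $\kappa=16e^2\alpha n^{-\delta}$ and $W=-\log y-\vartheta\log V+\kappa\Theta$. By the choice of $\kappa$, the terms containing $|A|^2$ have a nonpositive sum. So \eqref{y} and \eqref{V} yield, for large $n$,
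\begin{equation}\label{W}
\cL W\le(\alpha-1)\Bigl(Fk-\frac{2\vartheta Fs}{V}-\frac12\Bigr).
\end{equation}

Taking $Y=0$ in \eqref{ball} gives $k\le2s/q$, and \eqref{Fs} gives $Fs\le2\beta q$. If $q\ge32\beta b$, then
\[
Fk-\frac{2\vartheta Fs}V\le\frac{2Fs}{q}\Bigl(1-\frac{\vartheta q}{b+q}\Bigr)\le4\beta\Bigl(1-\vartheta+\frac bq\Bigr)\le\frac14 .
\]
If $q\le32\beta b$ and $y\le y_1:=(512\beta^3b)^{-1}$, then $Fk=F^2y\le1/4$. Thus $\cL W\le-(\alpha-1)/4$ wherever $y\le y_1$. For large $n$ this includes all points where $W\ge1-\log y_1$.

Let $\Gamma(\tau)=\max(-\log y-\vartheta\log V)$. The maximum principle gives, on $[\tau',\tau'+1]$,
\[
\Gamma(\tau)\le\max\bigl\{1-\log y_1,\ \Gamma(\tau')+4\beta\kappa-(\alpha-1)(\tau-\tau')/4\bigr\}.
\]
For large $n$ we have $4\beta\kappa\le(\alpha-1)/8$. Applying the estimate on consecutive intervals gives $\Gamma\le C$ for all large $\tau$.
\end{proof}

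\noindent{\bf Step 4.} \emph{The adjoint equation and the diameter.}

Given $\tau_1>\tau_*$, let $u$ solve the linear backward parabolic problem
\begin{equation}\label{adjoint}
\partial_\tau(u\,d\mu)=-\bigl(\Delta(Du)-2\operatorname{div}(Du\,a)\bigr)d\mu,\qquad u|_{\tau_1}=\frac{F}{\int F\,d\mu},
\end{equation}
on $[\tau_*,\tau_1]$. Here $Du$ is the product of $D$ and $u$. The solution is smooth and positive, and it has unit mass. Write $\E Z=\int Zu\,d\mu$. For smooth $Z$,
\begin{equation}\label{duality}
\frac d{d\tau}\E Z=\E\,\cL Z .
\end{equation}
Since $\int\nu\,d\mu=0$, equations \eqref{pf} give
\begin{equation}\label{means}
\E p=0,\qquad\E f(\tau)-1=e^{-\beta(\tau_1-\tau)}\bigl(\E f(\tau_1)-1\bigr).
\end{equation}

In unrescaled terms,
\[
e^{-\beta\tau_1}\E f(\tau_1)=(n+1)\Bigl(-\frac{d}{dt}\log|\Omega_t|\Bigr)^{-1}.
\]
The volume vanishes in finite time, so this tends to zero along a sequence $\tau_1\to\infty$. For any given $\tau$ we can therefore choose $\tau_1$ with $\E f(\tau)\le2$.

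Let $\tau$ be large and $L=\max|X|$ at time $\tau$. For every $Y$ in the rescaled body, \eqref{ball}, \eqref{means} and Lemma \ref{lem:max} give
\[
\E|X-Y|^2\le2\max(1/y)\,\E(f-Y\cdot p)\le C(1+L^2)^\vartheta .
\]
Use this with $Y=0$ and with a point such that $|Y|=L$. We obtain $L^2\le C(1+L^2)^\vartheta$, so $L\le C$. The other bounds in \eqref{bounds} follow from \eqref{Fs} and Lemma \ref{lem:max}. This proves Theorem \ref{thm1}. \qed

\section{Convergence to a round point}
\label{sec:round}

We now show that the rescaled solution tends to the unit sphere. The plan is to estimate the time integral of $\E B$ by a small multiple of itself. This produces times at which the solution is close to a sphere, and (F3) then applies.

\begin{theorem}\label{thm2}
For every $\alpha>1$ there is $n_0(\alpha)$ such that the following holds for all $n\ge n_0(\alpha)$. If $M_0\subset\mathbb R^{n+1}$ is any smooth closed strictly convex hypersurface, then the solution of \eqref{flow} contracts to a round point. That is, with the extinction point as origin, $M_t/R(t)$ converges in $C^\infty$ to the unit sphere, exponentially in $\tau$.
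\end{theorem}

\begin{remark}
The threshold $n_0$ is independent of $M_0$. It can be computed from the proof, but it is large, and it does not stay bounded as $\alpha\to1$ or $\alpha\to\infty$.
\end{remark}

\noindent\emph{Proof of Theorem \ref{thm2}.} Step 1 contains the entropy estimate. Steps 2 and 3 show that the speed and the position are close, on average, to those of the unit sphere. Step 4 closes the estimate, and Step 5 deduces convergence.

Fix $\tau_0\geq\tau_*$ as in Theorem \ref{thm1}. Let $\tau_1>\tau_0$, let $u$ solve \eqref{adjoint}, and set
\[
\av Z=\int_{\tau_0}^{\tau_1}\E Z\,d\tau,\qquad\Lambda=\frac{\av B}{n},\qquad\omega=\nabla\log(Du).
\]
The letter $K$ denotes constants that may depend on $n$, $\alpha$, $\tau_0$ and the solution, but \emph{not on $\tau_1$}. We write
\[
P\preceq\Lambda\qquad\text{if}\qquad P\le C\Lambda+K .
\]
By Theorem \ref{thm1}, $D\le C/n$ and $c\le y\le F^{-\gamma}$. For a tangent vector field $Z$, integration by parts reads
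\begin{equation}\label{parts}
\E[D\operatorname{div}Z]=-\E[D\,\omega\cdot Z].
\end{equation}
If a function $Z$ is only semiconvex, the singular part of $\Delta Z$ is nonnegative. Then \eqref{duality} is replaced by
\begin{equation}\label{semi}
\E Z(\tau_1)-\E Z(\tau_0)\le\av{\cL Z},
\end{equation}
with $\cL Z$ evaluated almost everywhere.

We also record bounds for the boundary terms. The area is at most $K$. For $n\ge\alpha$ we have $\det A\le h^n\le KF$, so $\int F\,d\mu\ge1/K$. Hence $u\le K$ and $\E F^{-1}\le K$ at time $\tau_1$. It follows that $|\E Z|\le K$ at both $\tau_0$ and $\tau_1$ for
\[
Z=\log F,\quad F^{-1},\quad y,\quad\log y,\quad q,\quad f .
\]
In particular, \eqref{means} gives
\begin{equation}\label{fmean}
|\av{f-1}|\le K .
\end{equation}

\noindent{\bf Step 1.} \emph{The entropy estimate.}

\begin{lemma}\label{lem:entropy}
For large $n$,
\[
|\av{z-1}|+\av{F(h-k)}+\av{D|\nabla\log y|^2}+\frac1n\av{D|a|^2+D|\omega|^2}\preceq\Lambda .
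\]
\end{lemma}

\begin{proof}
Apply \eqref{semi} to $-\log y$ and use \eqref{y}. Since $1-Fk=F(h-k)-(z-1)$,
\begin{equation}\label{e1}
(\alpha-1)\av{F(h-k)}+\av{D|\nabla\log y|^2}\le(\alpha-1)\av{z-1}+K .
\end{equation}
In particular $\av{z-1}\ge-K$. Equation \eqref{logF} gives
\begin{equation}\label{e2}
\av{D|a|^2}\le\alpha\av{z-1}+n\Lambda+K .
\end{equation}
Next, $\nabla\log u=\omega-\gamma a$. So \eqref{adjoint} and the equation for $d\mu$ yield
\[
\frac d{d\tau}\E\log u=n\,\E(z-1)+\E\bigl[D(\omega-2a)\cdot(\omega-\gamma a)\bigr].
\]
We have $\E\log u\le K$ at $\tau_1$, and $\E\log u\ge-K$ at $\tau_0$ by Jensen's inequality. Also $(\omega-2a)\cdot(\omega-\gamma a)\ge\frac12|\omega|^2-3|a|^2$. Integrating in time and inserting \eqref{e2}, we get
\[
(n-3\alpha)\av{z-1}+\tfrac12\av{D|\omega|^2}\le3n\Lambda+K .
\]
For $n\ge6\alpha$ this bounds $\av{z-1}$ and $\av{D|\omega|^2}$ as claimed. The remaining terms are bounded by \eqref{e1} and \eqref{e2}.
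\end{proof}

\noindent{\bf Step 2.} \emph{Fluctuations of the speed.}

\begin{lemma}\label{lem:speed}
For large $n$, $\av{(F-1)^2}\preceq\Lambda$.
\end{lemma}

\begin{proof}
Put $N=2\cdot8^{1/\gamma}$ and $\Sigma=\{F<1/N,\ y\le3\}$. We have the pointwise inequality
\begin{equation}\label{point}
c(F-1)^2\le y(1-Fk)+(z-1)+N^2F(h-k)+2\cdot\one_\Sigma .
\end{equation}
Indeed, where $F\ge1/N$,
\[
y(1-Fk)=\frac kF-k^2\ge F^{-\gamma}(1-z)-N^2F(h-k),
\]
and $(F^{-\gamma}-1)(1-z)\ge c(F-1)^2$ for $F\le C$. Where $F<1/N$ we have $Fk\le z\le1/2$, so the right side of \eqref{point} is at least $1/2$.

Applying \eqref{semi} to $-y$ gives $\av{y(1-Fk)}\le K$. By \eqref{point} and Lemma \ref{lem:entropy}, it remains to show that
\begin{equation}\label{slow}
\av{\one_\Sigma}\preceq\Lambda .
\end{equation}

To this end we use a function that detects slow points. It is a variant of the Lipschitz regularization of the arrival time. For $0\le\eta\le1/2$, let $d_\eta$ be the distance from the rescaled point $X$ to the body $R(t)^{-1}\Omega_{t+\eta(T-t)}$. Set
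\[
\psi=\max_{0\le\eta\le1/2}\bigl(\eta/\beta-Nd_\eta\bigr).
\]
The functions $d_\eta$ form a smooth family, so $\psi$ is semiconvex. Moreover $0\le\psi\le1$ and $|\nabla\psi|\le N$.

Let $F_*$ and $H_*=nF_*^{1/\alpha}$ be the speed and mean curvature of that body at its point nearest to $X$. The Hessian of the distance function is nonnegative and has trace at most $H_*$. Therefore
\begin{equation}\label{deta}
\partial_\eta d_\eta=F_*/\beta,\qquad
\cL d_\eta\ge d_\eta+(1-\eta)F_*-(\alpha-1)F-2D|a|-DH_* .
\end{equation}
Also $d_\eta\ge\eta F/(2\beta)$ by \eqref{harnack}. Consequently
\begin{equation}\label{support}
\{F<1/N\}\subset\{\psi>0\}\subset\{F<2/N\}.
\end{equation}
Where $\psi>0$, a maximizing $\eta$ is positive. Hence $NF_*\le1$, with equality unless $\eta=1/2$. In both cases $\eta/\beta+(1-\eta)NF_*\ge1/(2\beta)$. In addition $DH_*=\alpha F^\gamma F_*^{1/\alpha}\le CF^\gamma$. The maximizing function touches $\psi$ from below, so \eqref{deta} gives
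\begin{equation}\label{psi}
\cL\psi\le\psi-\frac1{2\beta}+CF^\gamma+CD|a|\qquad\text{a.e. on }\{\psi>0\}.
\end{equation}

Let $\chi=(1/y-1/4)_+^m$ with $m=2+2/(\alpha-1)$. This is a convex nonincreasing $C^2$ function of $y$. Since $y\ge c$, we have $\chi\le C$ and $m\chi\le-y\chi'\le C\sqrt\chi$. On $\{\chi\psi>0\}$ we have $y<4$ and $F^\gamma\le1/8$. Thus $k=yF^\gamma h\le h/2$ and $Fk\le1/2$ there, and by \eqref{y}
\[
z\le2F(h-k),\qquad\cL\chi\le-\tfrac12m(\alpha-1)\chi\le-\chi .
\]
Combining this with \eqref{psi} and Young's inequality, we find almost everywhere on $\{\chi\psi>0\}$
\begin{align*}
\cL(\chi\psi)&\le\chi\Bigl(-\frac1{2\beta}+CF^\gamma+CD|a|\Bigr)+C\sqrt\chi\,D|\nabla\log y|\\
&\le-\frac\chi{4\beta}+CF(h-k)+\frac CnD\bigl(|a|^2+|\nabla\log y|^2\bigr).
\end{align*}
On the complement, $\cL(\chi\psi)=0$ almost everywhere. The product $\chi\psi$ is semiconvex and bounded by $C$. So \eqref{semi} and Lemma \ref{lem:entropy} give $\av{\chi\one_{\{\psi>0\}}}\preceq\Lambda$. On $\Sigma$ we have $\chi\ge12^{-m}$, and $\psi>0$ by \eqref{support}. This proves \eqref{slow}.
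\end{proof}

We note a consequence. Let $\phi$ be a function depending only on $\alpha$, bounded on $(0,C]$, of class $C^2$ near $1$, and with $\phi(1)=0$. Then $\phi(F)$ differs from a constant multiple of $z-1=F^{1+1/\alpha}-1$ by at most $C(F-1)^2$. Hence
\begin{equation}\label{phi}
|\av{\phi(F)}|\preceq\Lambda .
\end{equation}

\noindent{\bf Step 3.} \emph{Fluctuations of the position.}

Define
\[
J(\tau)=\E\Bigl[|X-\nu|^2+(F-1)^2+\frac1nD|\omega|^2\Bigr],\qquad S=\{F<1/2\}.
\]

\begin{lemma}\label{lem:position}
For large $n$, $\displaystyle\int_{\tau_0}^{\tau_1}J\,d\tau+\av{f\one_S}\preceq\Lambda$.
\end{lemma}

\begin{proof}
The tangential part of $X$ satisfies $\operatorname{div}X^\top=n-Hs$. So \eqref{parts} gives
\begin{equation}\label{mink}
\alpha\av{F^\gamma-Fs}=-\av{D\,\omega\cdot X^\top}.
\end{equation}
Equation \eqref{q} can be written as
\[
|X-F\nu|^2=\tfrac12\cL q+2Da\cdot X^\top+\beta(F^\gamma-Fs)+(F^2-F^\gamma).
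\]
Average this identity and use \eqref{phi} and \eqref{mink}:
\[
\av{|X-F\nu|^2}\le C\av{D(|a|+|\omega|)|X^\top|}+C\Lambda+K .
\]
We have $|X^\top|\le|X-F\nu|$, and $\av{D^2|a|^2+D^2|\omega|^2}\preceq\Lambda$ by Lemma \ref{lem:entropy}. Young's inequality gives $\av{|X-F\nu|^2}\preceq\Lambda$. With Lemmas \ref{lem:entropy} and \ref{lem:speed}, this proves the bound for $J$. By \eqref{mink} it also gives $|\av{F^\gamma-Fs}|\preceq\Lambda$.

Since $s$ and $F$ are bounded, Taylor expansion at $s=F=1$ shows that
\[
\bigl|f\one_{S^c}-1-(Fs-F^\gamma)+(z-1)\bigr|\le C\bigl((s-1)^2+(F-1)^2\bigr).
\]
As $|s-1|\le|X-\nu|$, we get $|\av{f\one_{S^c}-1}|\preceq\Lambda$. Now \eqref{fmean} yields $\av{f\one_S}\preceq\Lambda$.
\end{proof}

\noindent{\bf Step 4.} \emph{Closing the estimate.}

To bound $B$ we need to pass from $f=s/F$ to $1/F$ on $S$. This is immediate when $s\ge\rho$. The next lemma deals with the remaining times.

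\begin{lemma}\label{lem:hardy}
Let $n$ be large. If $\min s<\rho$ at a time $\tau\in[\tau_0,\tau_1]$, then $J(\tau)\ge c/n$.
\end{lemma}

\begin{proof}
Choose a unit vector $\theta$ with $s(\theta)<\rho$, and put
\[
Z=2\rho-X\cdot\theta\ge\rho\ge1/n,\qquad g=2\rho+|X-\nu| .
\]
Then $|\nu\cdot\theta+Z|\le g$. Applying \eqref{parts} to the field $\theta^\top/Z$ gives
\[
\E\frac{F^\gamma|\theta^\top|^2}{Z^2}=\E\frac{nF\,\nu\cdot\theta-F^\gamma\omega\cdot\theta}{Z}.
\]
Since $|\theta^\top|^2\ge1-2g^2-2Z^2$, the left side is at least
\[
\E[F^\gamma Z^{-2}]-Cn^2\E g^2-C .
\]
The right side is at most
\[
-n\E F+\E\frac{nFg+F^\gamma|\omega|}{Z}\le-n\E F+\E[F^\gamma Z^{-2}]+Cn^2\E g^2+Cn\,\E[D|\omega|^2].
\]
Therefore
\[
1-\sqrt J\le\E F\le C\bigl(n^{-1}+n\rho^2+nJ\bigr).
\]
Since $n\rho^2=n^{2\delta-1}\to0$, the lemma follows.
\end{proof}

We claim that at every time in $[\tau_0,\tau_1]$,
\begin{equation}\label{tail}
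\E[F^{-1}\one_S]\le\rho^{-1}\E[f\one_S]+C\sqrt n\,J .
\end{equation}
This is clear if $\min s\ge\rho$. Otherwise let $x_0$ be the center from Theorem \ref{thm1}. As $s-x_0\cdot\nu\ge\rho$ and $\E p=0$,
\[
\rho\,\E[F^{-1}\one_S]\le\E[(f-x_0\cdot p)\one_S]\le\E[f\one_S]+2\rho\,|\E[p\one_{S^c}]| .
\]
Applying \eqref{parts} to the tangential parts of constant vectors gives $\alpha\E[F\nu]=\E[D\omega]$. Also $|p\one_{S^c}-F\nu|\le C|F-1|$. Hence $|\E[p\one_{S^c}]|\le C\sqrt J$. By Lemma \ref{lem:hardy} this is at most $C\sqrt n\,J$, which proves \eqref{tail}.

Equation \eqref{Fj} with $j=-1$ reads $\cL F^{-1}=(\alpha(1-z)-B)/F$. Average it, and apply \eqref{phi} to $F^{-1}(1-z)\one_{S^c}$. Since $F\le C$,
\[
n\Lambda\le C\av{B/F}\le C\av{F^{-1}\one_S}+C\Lambda+K .
\]
By \eqref{tail} and Lemma \ref{lem:position},
\[
n\Lambda\le C\bigl(n^{1-\delta}+\sqrt n\,\bigr)\Lambda+K .
\]
The constant $C$ depends only on $\alpha$. So $\Lambda\le K$ for $n\ge n_0(\alpha)$, and
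\begin{equation}\label{finite}
\int_{\tau_0}^{\tau_1}J\,d\tau\le K\qquad\text{for every }\tau_1>\tau_0 .
\end{equation}

\noindent{\bf Step 5.} \emph{Passing to the limit.}

From now on $n$ is fixed. Let $\tau_1\to\infty$ in \eqref{finite}, and each time pick a point of the second half of $[\tau_0,\tau_1]$ at which $J$ is smallest. We obtain times $\tau^j\to\infty$ and densities $u_j$ for which $J\to0$. The functions $v_j=\sqrt{Du_j}$ then satisfy
\[
\int|\nabla v_j|^2d\mu\to0,\qquad\int v_j^2\,d\mu\to\frac\alpha n,\qquad\int v_j^2|X-\nu|^2d\mu\to0 .
\]
By Theorem \ref{thm1}, the rescaled hypersurfaces are uniformly bi-Lipschitz images of the sphere. They therefore satisfy a uniform Poincar\'e inequality. It follows that $\|v_j-\bar v_j\|_{L^2}\to0$ for constants $\bar v_j$ bounded away from zero. Consequently $\int|X-\nu|^2d\mu\to0$, and so $\int(|X|-1)^2d\mu\to0$.

Any Hausdorff limit of the rescaled bodies at the times $\tau^j$ has interior points. By weak convergence of the boundary measures, its boundary lies in the unit sphere. Hence these bodies converge to the unit ball.

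Let $t_j$ correspond to $\tau^j$, and let $R_j=R(t_j)$. Consider the solutions
\[
M^j_t=R_j^{-1}M_{t_j+R_j^\beta t},\qquad0\le t\le1/(2\beta),
\]
of \eqref{flow}. By comparison with spheres, their support functions converge uniformly to $(1-\beta t)^{1/\beta}$. By \eqref{harnack}, $s(\theta,0)-s(\theta,t)\le2tF(\theta,t)$. Hence $F\ge1/4$ for $1/(4\beta)\le t\le1/(2\beta)$ and large $j$. Together with \eqref{bounds}, this bounds all principal curvatures above and below by positive constants on that interval.

The equation for the support function,
\[
\partial_ts=-\Bigl(\frac1n\operatorname{tr}\bigl[(\nabla^2_{\mathbb S^n}s+s\,\mathrm{Id})^{-1}\bigr]\Bigr)^\alpha,
\]
is thus uniformly parabolic there, and it is concave in the second derivatives. Krylov's interior estimates for concave parabolic equations and the Schauder estimates (see \cite{Lie96}) bound all derivatives of $s$ at $t=1/(2\beta)$. Therefore $M^j_{1/(2\beta)}$ converges smoothly to a sphere. For large $j$ it satisfies the pinching condition in (F3), and Theorem \ref{thm2} follows. \qed

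\end{document}
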